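\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\SU{{\rm SU}}
\newcommand\one{\mathbf{1}}
\newcommand\tr{\operatorname{tr}}

\begin{document}

\title[Logarithmic convergence of special Lagrangians]{A special Lagrangian submanifold of complex space with logarithmic convergence to its tangent cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a special Lagrangian submanifold of $\C^m$ can approach its tangent cone at an isolated singular point at a merely logarithmic rate. This happens for every $m\geq3$, and with a cone of multiplicity one for every $m\geq 8$. We also answer a question of Joyce: the Harvey--Lawson cones in $\C^8$ and $\C^9$ are not Jacobi integrable.
\end{abstract}
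\maketitle

\section*{Introduction}

We construct special Lagrangian submanifolds with an isolated singularity whose rescalings converge more slowly than any power of the radius.

Let $C\subset\C^m$, $m\geq3$, be a special Lagrangian cone whose link $\Sigma=C\cap S^{2m-1}$ is smooth. Then $\Sigma$ is minimal and Legendrian. Each eigenfunction of its Laplacian with eigenvalue $2m$ defines an infinitesimal deformation of $\Sigma$ as a minimal Legendrian submanifold. The cone is called {\em Jacobi integrable} if all these deformations are tangent to smooth families of minimal Legendrian submanifolds. It is called {\em rigid} if they all come from $\SU(m)$, so rigid cones are Jacobi integrable. Building on the work of Allard and Almgren \cite{AA}, Simon \cite{S}, and Adams and Simon \cite{AS}, Joyce proves the following in \cite[\S6]{J1}.

\medskip
\noindent{\bf Theorem} [Joyce] {\em Suppose that a special Lagrangian integral current has, at an interior point, a tangent cone $C$ of multiplicity one with smooth link. If $C$ is Jacobi integrable, then the point is a conical singularity. In particular the rescalings of the current by $r^{-1}$ converge to $C$ at a rate $O(r^\epsilon)$ for some $\epsilon>0$.}
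\medskip

Without integrability the tangent cone is still unique \cite{S}, but only a logarithmic rate is guaranteed. Adams and Simon \cite{AS} show that logarithmic rates occur for minimal submanifolds; their construction does not impose the Lagrangian condition. For area minimizing currents of dimension two, White \cite{W} obtains a power rate whatever the multiplicity.

The basic examples of special Lagrangian cones are those of Harvey and Lawson \cite{HL},
\[
C^m_{HL}=\{z\in\C^m:\ |z_1|=\dots=|z_m|,\ z_1\cdots z_m\geq0\}.
\]
Joyce \cite[\S3]{J2} shows that $C^m_{HL}$ is rigid exactly when $m\neq8,9$, and raises the question whether the two exceptions are Jacobi integrable. Rigidity has since been studied by Haskins \cite{H2} for cones over $2$-tori and by Ohnita \cite{O} for other homogeneous links. To our knowledge, no special Lagrangian cone with embedded link was known to be non-integrable, and it was not known whether the hypothesis of Joyce's theorem can be removed. We settle both points.

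\begin{theorem}\label{t1}
The cones $C^8_{HL}$ and $C^9_{HL}$ are not Jacobi integrable. For every $m\geq10$ there is also a special Lagrangian cone $C^m\subset\C^m$, whose link is an embedded torus, that is not Jacobi integrable.
\end{theorem}

\begin{theorem}\label{t2}
Let $(m,C,N,\delta)$ be any row of the table
\[
\begin{array}{c|c|c|c}
m&C&N&\delta\\ \hline
8&C^8_{HL}&1&1/2\\
9&C^9_{HL}&1&1\\
\geq10&C^m&1&1\\
\geq3&C^m_{HL}&7&1
\end{array}
\]
There is a special Lagrangian submanifold $L$, properly embedded in a punctured ball about $0\in\C^m$, whose closure is an area minimizing current with an isolated singularity at $0$. Its unique tangent cone at $0$ is $C$ with multiplicity $N$. For some $c>1$ and all small $r$, the Hausdorff distance satisfies
\[
c^{-1}|\log r|^{-\delta}\leq d_H\big(r^{-1}L\cap S^{2m-1},\,C\cap S^{2m-1}\big)\leq c\,|\log r|^{-\delta}.
\]
\end{theorem}

Thus integrability cannot be dropped from Joyce's theorem in any dimension $m\geq8$, and White's power rate fails already in dimension three. We do not decide whether multiplicity one examples exist for $3\leq m\leq7$.

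Our first step resembles the method that Bedulli and Gori \cite{BG} apply to a Lagrangian $\SU(2)$-orbit in $\C P^3$. The spectrum of an orbit is read off from the representations of the group, and a finite group selects the admissible vectors. They ask whether a positive eigenvalue lies below the critical one. Here the finite group serves to isolate a single eigenfunction lying exactly at the critical eigenvalue, and we compute how it interacts with itself. To pass from this obstruction to a slowly decaying solution we follow the scheme of \cite{AS}, with weighted spaces as in \cite{CCR}, and we include a full proof.

\section{The cones $C\subset\C^m$ and their critical eigenvalue $2m$}

\paragraph{\bf The Harvey--Lawson orbit}
Put $\one=(1,\dots,1)$, $W=\one^\perp\subset\R^m$ and $\Gamma_0=W\cap2\pi\Z^m$. The link of $C^m_{HL}$ is the orbit through $\one/\sqrt m$ of the maximal torus $W/\Gamma_0$ of $\SU(m)$. The formula
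\begin{equation}\label{chart}
z_j(x,q,p)=\Big(\frac{1+p_j}{m}\Big)^{1/2}e^{i(x_j-q/m)}
\end{equation}
gives coordinates on a neighbourhood of this orbit in $S^{2m-1}$. Here $x\in W/\Gamma_0$, $|q|<\pi$, and $p\in W$ with all $p_j>-1$. The contact form is
\[
\sum_j|z_j|^2\,d\arg z_j=\frac1m(p\cdot dx-dq).
\]
Hence a Legendrian submanifold transverse to the fibres $x=\mathrm{const}$ is locally of the form $q=u(x)$, $p=\nabla u(x)$.

We regard functions on $W$ as functions on $\R^m$ that are constant in the direction $\one$. We write $u_j=\partial u/\partial x_j$, so that $\sum_ju_j=0$, and $D^2u$ for the Hessian in $x$.

\medskip
\paragraph{\bf The phase of a graph}
Let $t=-\log r$. For a function $u(t,x)$ with all $u_j>-1$, use formula \eqref{chart} to define
\begin{equation}\label{F}
F_u(t,x)=e^{-t}z\big(x,\,u-\tfrac12u_t,\,\nabla u\big).
\end{equation}
This is an immersion. It is Lagrangian, because $\sum|z_j|^2d\arg z_j$ pulls back to the exact form $d(e^{-2t}u_t)/2m$. Therefore
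\[
F_u^*(dz_1\wedge\dots\wedge dz_m)=e^{-mt}\,\Phi\;dt\wedge\mathrm{vol}_W,
\]
where $\Phi$ is a nowhere zero smooth function of the $2$-jet of $u$, with no explicit dependence on $(t,x)$. The admissible jets form a convex set. So we may define
\[
E(u)=-2\arg\big(\Phi/\Phi(0)\big),\qquad E(0)=0,
\]
with a continuous branch of the argument.

If $E(u)=0$, then $F_u$ is special Lagrangian. If $u$ does not depend on $t$, then $F_u$ is a cone, and its link is minimal exactly when $E(u)$ is constant. The operator $E$ commutes with translations and with permutations of the coordinates. It also commutes with the involution
\[
(\iota u)(t,x)=-u(t,-x),
\]
which corresponds to complex conjugation.

\begin{lemma}\label{phase}
{\rm(a)} If $u=u(x)$ and $Y=\operatorname{diag}(1+u_j)$, then
\begin{equation}\label{E}
E(u)=2u-2\arg\det\big(Y-\tfrac i2D^2u\big)=2u+2\tr\arctan\big(\tfrac12Y^{-1}D^2u\big).
\end{equation}
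{\rm(b)} Let $u_0(x)$ satisfy $E(u_0)=0$, and let $\Delta\geq0$ be the Laplacian of the link of $F_{u_0}$. The linearization of $mE$ at $u_0$ is
\[
\mathcal L=\partial_t^2-(m+2)\partial_t+2m-\Delta .
\]
\end{lemma}

\begin{proof}
(a) The product $z_1\cdots z_m$ has argument $-u$. The $\C^m$-valued form $(d\log z_j)_j$ sends $\partial_t$ to $-\one$. Modulo $\C\one$, it sends $\xi\in W$ to $i(I-\frac i2Y^{-1}D^2u)\xi$. The matrix $I-\frac i2Y^{-1}D^2u$ fixes $\one$, so it has the same determinant on $\C^m/\C\one$ as on $\C^m$. Since $Y>0$, the eigenvalues of $Y^{-1}D^2u$ are real, and \eqref{E} follows.

(b) Let $\dot F$ be the variation field of $F_{u_0+av}$ at $a=0$, and let $\omega=\frac12\sum d|z_j|^2\wedge d\arg z_j$. On the cone,
\[
\omega(\dot F,\cdot)=\frac{e^{-2t}}{2m}\big(\nabla v\cdot dx+(v_t-2v)\,dt\big)=\frac1{2m}\,d(r^2v).
\]
So the normal part of $\dot F$ is $J\operatorname{grad}(-r^2v/2m)$. On a Lagrangian of constant phase, a variation with normal part $J\operatorname{grad}h$ changes the phase by $\operatorname{div}\operatorname{grad}h$. The variation of $mE$ is therefore $\operatorname{div}\operatorname{grad}(r^2v)=\mathcal Lv$.
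\end{proof}

Expanding \eqref{E} at $u=0$ we obtain
\begin{equation}\label{exp}
E(u)=\sum_ju_{jj}+2u+Q_2(u,u)+Q_3(u)+O(\|u\|_{C^2}^4),
\end{equation}
where
\[
Q_2(u,v)=-\frac12\sum_j(u_jv_j)_j,\qquad Q_3(u)=\sum_ju_j^2u_{jj}-\frac1{12}\tr(D^2u)^3 .
\]
For periodic functions, integration by parts gives the symmetric expression
\begin{equation}\label{sym}
\int w\,Q_2(u,v)\,dx=\frac12\int\sum_ju_jv_jw_j\,dx .
\end{equation}

\medskip
\paragraph{\bf The finite symmetry groups}
The metric induced on the orbit is $|dx|^2/m$. Thus the character $e^{i\alpha\cdot x}$, $\alpha\in W$, has eigenvalue $m|\alpha|^2$, and the critical eigenvalue corresponds to $|\alpha|^2=2$. We use three triples $\alpha^1,\alpha^2,\alpha^3$ of such vectors. In each case put $s_i=\alpha^i\cdot x$, and let $\Gamma\subset\Gamma_0$ be the sublattice on which all the $s_i$ take values in $2\pi\Z$.

\smallskip
\noindent(A) Let $m=8$, index the coordinates by $\epsilon\in\{\pm1\}^3$, and put $\alpha^i_\epsilon=\epsilon_i/2$. These three vectors are orthogonal. On $W$ we have $s_i=\sum_{\epsilon_i=1}x_\epsilon$, so $\Gamma=\Gamma_0$.

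\smallskip
\noindent(B) Let $m=9$ and $\alpha^1=\frac13(2,2,2,-1,\dots,-1)$. Obtain $\alpha^2,\alpha^3$ by permuting cyclically the three consecutive triples of coordinates. On $W$ we have $s_1=x_1+x_2+x_3$, and similarly for $s_2,s_3$. Again $\Gamma=\Gamma_0$.

\smallskip
\noindent(C) Let $m\geq3$, and complete with zeros the vectors
\[
\alpha^1=\tfrac17(8,-5,-3),\qquad\alpha^2=\tfrac17(-3,8,-5),\qquad\alpha^3=\tfrac17(-5,-3,8).
\]
Translation by $2\pi n\in\Gamma_0$ changes $(s_1,s_2,s_3)$, modulo $2\pi$, by
\begin{equation}\label{shift}
\frac{2\pi\chi}7\,(1,4,2),\qquad \chi=n_1+2n_2+4n_3 .
\end{equation}
Every residue of $\chi$ modulo $7$ occurs, so $\Gamma$ has index $7$.

\smallskip
Let $K$ be generated by all translations of $W$ that preserve the $s_i$ modulo $2\pi$, together with a finite group. In case (A) this is the symmetry group of the cube $\{\pm1\}^3$, which acts on the $s_i$ by signed permutations. In cases (B) and (C) it is generated by $\iota$ and by the coordinate permutation of order three that permutes the $\alpha^i$. The group $K$ acts on functions on $W/\Gamma$, and we denote by $X$ the space of invariant functions.

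The frequencies of a function in $X$ lie in the lattice generated by the $\alpha^i$. In case (A) this lattice is cubic. In cases (B) and (C) it is hexagonal, since $\alpha^1+\alpha^2+\alpha^3=0$. In all cases its shortest nonzero vectors are exactly the $\pm\alpha^i$. Imposing invariance under the finite group, we find that the $2m$-eigenspace in $X$ is spanned by
\begin{equation}\label{phi}
\varphi=\sum_{i=1}^3\cos s_i\ \text{ in case (A)},\qquad
\varphi=-\sum_{i=1}^3\sin s_i\ \text{ in cases (B), (C)}.
\end{equation}

\medskip
\paragraph{\bf The computation of the obstruction}
Consider case (A). Here $\varphi_{jj}=-\varphi/4$ for every $j$, whence
\[
Q_2(\varphi,\varphi)=\frac\varphi4\sum_j\varphi_j=0 .
\]
Moreover $|\nabla\varphi|^2=2\sum\sin^2s_i$, and the eigenvalues of $D^2\varphi$ are $0$ and the three numbers $-2\cos s_i$. Therefore
\[
Q_3(\varphi)=-\frac\varphi2\sum_i\sin^2s_i+\frac23\sum_i\cos^3s_i .
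\]
The coefficient of each $\cos s_i$ in the Fourier series of this function is
\[
-\frac12\Big(\frac14+\frac12+\frac12\Big)+\frac23\cdot\frac34=-\frac18 .
\]
Hence
\begin{equation}\label{obsA}
E(a\varphi)=a^3Q_3(\varphi)+O(a^4),\qquad\int\varphi\,Q_3(\varphi)\,dx<0 .
\end{equation}

In cases (B) and (C) put $S=\sum_j\alpha^1_j\alpha^2_j\alpha^3_j$, which equals $2/3$ and $360/343$ respectively. Since $s_1+s_2+s_3=0$, the product $\cos s_1\cos s_2\cos s_3$ has mean $1/4$. All other cubic monomials in the $\cos s_i$ have mean zero. By \eqref{sym}, the mean of $\varphi\,Q_2(\varphi,\varphi)$ is $-3S/4$. Hence
\begin{equation}\label{obsB}
E(a\varphi)=a^2Q_2(\varphi,\varphi)+O(a^3),\qquad\int\varphi\,Q_2(\varphi,\varphi)\,dx<0 .
\end{equation}

\medskip
\paragraph{\bf The cones in dimension $m\geq10$}
We call this case (D). Complete the vectors of case (B) with zeros, and define $\varphi$ by \eqref{phi}. This function is no longer $\Gamma_0$-periodic, so we pass to another embedded link on which it is single valued. The cone we use is one of the torus invariant cones studied in \cite{H1,J3}. The identity \eqref{twist} below expresses in our coordinates the twisted product construction of \cite{CLU,HK}.

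Let $\nu=(1,\dots,1,-9,0,\dots,0)$, with nine entries equal to $1$, and put $s=\nu\cdot x$. By \eqref{E}, a function $f(s)$ with $|f|<\pi/2$ satisfies $E(f)=0$ exactly when
\begin{equation}\label{ode}
f''\Big(\frac9{1+f'}+\frac{81}{1-9f'}\Big)+2\tan f=0 .
\end{equation}
This equation has the first integral $(1+f')^9(1-9f')\cos^2f$, which has a nondegenerate maximum at $f=f'=0$. So for small $\epsilon>0$ the solution $f_\epsilon$ with $f_\epsilon(0)=0$ and $f_\epsilon'(0)=\epsilon$ is periodic. It is odd, by uniqueness. Its least period $\ell(\epsilon)$ is smooth and tends to $2\pi\sqrt{45}$ as $\epsilon\to0$.

We claim that $\ell$ is not constant near $0$. In the variable $\tau=s/\sqrt{45}$, the expansion \eqref{exp} reads
\[
2(\ddot f+f)-P_3\dot f\ddot f+P_4\dot f^2\ddot f-\tfrac23\ddot f^{\,3}+\dots=0,
\]
where $P_k=\sum_j(\nu_j/\sqrt{45})^k$. Thus $P_3^2=256/45$ and $P_4=146/45$. If $\ell$ were constant, the $f_\epsilon$ would be $2\pi$-periodic in $\tau$, and we could parametrize them by their coefficient $a$ of $\sin\tau$. The terms of order $a^2$ would give
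\[
f=a\sin\tau+\frac{P_3}{12}a^2\sin2\tau+O(a^3).
\]
The coefficient of $a^3\sin\tau$ in the equation would then be
\[
\frac{P_3^2}{12}-\frac{P_4}4+\frac12=\frac{22}{135}\neq0,
\]
a contradiction.

We can therefore fix a small $\epsilon>0$ such that $\ell'(\epsilon)\neq0$ and $\ell(\epsilon)/2\pi$ is a rational number whose numerator in lowest terms is divisible by $3$. Write $f=f_\epsilon$ and $\ell=\ell(\epsilon)$, and set
\[
u_0=f(s),\qquad\Gamma=\{\gamma\in\Gamma_0:\ \nu\cdot\gamma\in\ell\Z\}.
\]
The lattice $\Gamma$ has finite index in $\Gamma_0$. The pair $(f(s),f'(s))$ determines $s$ modulo $\ell$. Hence $x\mapsto z(x,u_0,\nabla u_0)$ embeds $W/\Gamma$ in the sphere. We let $C^m$ be the cone over its image.

If $2\pi n\in\Gamma$, then $3$ divides $n_1+\dots+n_9-9n_{10}$, and hence $n_1+\dots+n_9$. So $\alpha^i\cdot n\in\Z$, and $\varphi$ is defined on $W/\Gamma$. Define $K$ and $X$ as in case (B), allowing only translations that also preserve $s$ modulo $\ell$. Then $u_0\in X$.

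\begin{lemma}\label{lD}
The functions $v(a)=f(s+a\varphi)+a\varphi$ belong to $X$, and for small $a$
\begin{equation}\label{twist}
E(v(a))=E(a\varphi).
\end{equation}
The $2m$-eigenspace of the link of $C^m$ in $X$ is spanned by $\psi=v'(0)=(1+f')\varphi$. Moreover $\int\psi\,Q_2(\varphi,\varphi)<0$ for the Riemannian measure of the link.
\end{lemma}

\begin{proof}
Invariance is clear, since $f$ and $\varphi$ are odd. Put $h=a\varphi$ and $n=\nu+\nabla h$, and evaluate $f,f',f''$ at $s+h$. For $u=v(a)$ we have
\[
1+u_j=(1+f')(1+h_j)\quad(j\leq9),\qquad 1+u_{10}=1-9f',
\]
\[
D^2u=f''\,nn^T+(1+f')D^2h .
\]
Let $Z$ be the upper left $9\times9$ block of $\operatorname{diag}(1+h_j)-\frac i2D^2h$. Then
\[
Y-\tfrac i2D^2u=\operatorname{diag}\big((1+f')Z,\,1-9f',\,1,\dots,1\big)-\tfrac i2f''\,nn^T .
\]
The matrix $Z$ sends $(1,\dots,1)$ to $(n_1,\dots,n_9)$, whose entries have sum $9$. By the formula for a rank one perturbation, the determinant is
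\[
(1+f')^9(1-9f')\,\det Z\cdot\Big[1-\frac i2f''\Big(\frac9{1+f'}+\frac{81}{1-9f'}\Big)\Big].
\]
By \eqref{ode} the bracket equals $1+i\tan f$. So \eqref{twist} follows from \eqref{E}. Differentiating at $a=0$ and using Lemma \ref{phase}(b), we get $\Delta\psi=2m\psi$.

Let $V\subset W$ consist of the vectors supported in the first nine coordinates. Split $x=x'+x''$ with $x'\in V$ and $x''\perp V$, and note that $s$ depends only on $x''$. By \eqref{chart}, the induced metric is
\[
\frac{1+f'(s)}m\,|dx'|^2+g'',
\]
where $g''$ is a metric in the variables $x''$ whose coefficients depend only on $s$. So the volume density depends only on $s$, and the last assertion of the lemma follows from \eqref{obsB}. Furthermore, for $\alpha\in V$,
\[
\Delta\big(e^{i\alpha\cdot x}\xi(s)\big)=e^{i\alpha\cdot x}\Big(\Delta\xi+\frac{m|\alpha|^2}{1+f'}\,\xi\Big).
\]
The expression in parentheses is a Sturm--Liouville operator on $\R/\ell\Z$. A function in $X$ is a sum of such products, with $\alpha\in\Z\alpha^1+\Z\alpha^2$. There are three cases.

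\smallskip
\noindent$\bullet$ If $|\alpha|^2=2$, then $1+f'$ is a positive eigenfunction with eigenvalue $2m$. So $2m$ is the lowest eigenvalue, and it is simple.

\noindent$\bullet$ If $|\alpha|^2>2$, the potential is strictly larger, and all eigenvalues exceed $2m$.

\noindent$\bullet$ If $\alpha=0$, a $2m$-eigenfunction in $X$ is an odd solution of the linearization of \eqref{ode}. It is therefore a multiple of $\xi=\partial_\epsilon f_\epsilon$. But $\xi(s+\ell)-\xi(s)=-\ell'(\epsilon)f'(s)$, so $\xi$ is not $\ell$-periodic.

\smallskip
Only the first case contributes, and the finite group leaves just the multiples of $\psi$.
\end{proof}

\paragraph{\bf The proof of Theorem \ref{t1}}
Let $\psi=\varphi$ in cases (A) and (B), and let $\psi$ be as in Lemma \ref{lD} in case (D). Suppose that $\psi$ is tangent to a smooth family of minimal Legendrian submanifolds. These are given by functions $u_a$ on $W/\Gamma$, not necessarily in $X$, with $\partial_au_a=\psi$ at $a=0$. Each $E(u_a)$ is a constant, of size $O(a^2)$. Since $E(u+c)=E(u)+2c$ for constant $c$, we may assume that $E(u_a)=0$.

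In case (B) put $v(a)=a\varphi$, and in case (D) take $v(a)$ from Lemma \ref{lD}. Writing $u_a=v(a)+a^2w+O(a^3)$, we obtain
\[
mQ_2(\varphi,\varphi)+(2m-\Delta)w=0 .
\]
Integration against $\psi$ contradicts \eqref{obsB} or Lemma \ref{lD}.

In case (A) write $u_a=a\varphi+a^2w+a^3\tilde w+O(a^4)$. The terms of order three in \eqref{exp} give
\[
\sum_j\tilde w_{jj}+2\tilde w+2Q_2(\varphi,w)+Q_3(\varphi)=0 .
\]
By \eqref{sym}, $\int\varphi\,Q_2(\varphi,w)=\int w\,Q_2(\varphi,\varphi)=0$. Integration against $\varphi$ therefore contradicts \eqref{obsA}. \qed

\section{The submanifold $L$ and its rate of convergence}

\paragraph{\bf The slowly decaying solution}
In any of the four cases let $\Sigma=W/\Gamma$, with the metric induced by $F_{u_0}$. Here $u_0=0$ in cases (A), (B) and (C). We have established the following two properties, with $k=3$ in case (A) and $k=2$ otherwise.
\begin{enumerate}
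\item[(i)] The $2m$-eigenspace of $\Delta$ in $X$ is spanned by one function $\psi$.
\item[(ii)] There is a smooth family $v(a)\in X$ with $v(0)=u_0$, $v'(0)=\psi$ and
\[
mE(v(a))=a^kb+O(a^{k+1}),\qquad\int_\Sigma b\,\psi<0 .
\]
\end{enumerate}

\begin{theorem}\label{t3}
Let $\delta=1/(k-1)$. There are $A,t_0>0$ and a smooth solution of $E(u)=0$ on $(t_0,\infty)\times\Sigma$ such that
\[
u=u_0+At^{-\delta}\psi+O(t^{-3\delta/2}).
\]
The same bound holds for the first and second derivatives of the remainder.
\end{theorem}

\begin{proof}
Put $\Pi h=\int h\psi/\int\psi^2$ and $h^\perp=h-(\Pi h)\psi$, so that $b=-c\psi+b^\perp$ with $c>0$. Define $A>0$ by $cA^{k-1}=(m+2)\delta$. Since $k\delta=1+\delta$, the function $a_0=At^{-\delta}$ satisfies
\begin{equation}\label{a0}
(m+2)a_0'+ca_0^k=0,\qquad cka_0^{k-1}=\frac{(m+2)(1+\delta)}t .
\end{equation}
We look for a solution of the form
\[
u=v(a(t))+w,\qquad a=a_0+\eta,\qquad w(t,\cdot)\in X,\qquad\Pi w=0 .
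\]
For $t_0\geq2$ we use the norms
\[
|h|_{j,\mu}=\sup_{t\geq t_0}t^\mu\|h\|_{C^{j,1/2}([t,t+1]\times\Sigma)},
\]
\[
\|(\eta,w)\|=|\eta|_{0,\,3\delta/2}+|\eta'|_{1,\,1+3\delta/2}+|w|_{2,\,1+3\delta/4}.
\]
Below, $B$ denotes constants independent of $t_0$.

\smallskip
\noindent{\em The linear equation for $w$.} Let $h$ take values in $X$, with $\Pi h=0$. Extend it to $\R\times\Sigma$ by reflecting in $t=t_0$ and cutting off, so that it vanishes for $t\leq t_0-1$. On the $\lambda$-eigenspace of $\Delta$, the operator $\mathcal L$ has characteristic roots
\[
\frac{m+2}2\pm\sqrt{\frac{(m-2)^2}4+\lambda}\,.
\]
They are real, they differ by at least $1$, and neither vanishes unless $\lambda=2m$. By (i), this eigenvalue does not occur in $h$. The spectrum is discrete, so the bounded Green functions for the other eigenvalues are all dominated by $e^{-\sigma|t|}$ for a single $\sigma>0$.

Convolution with these Green functions gives a solution of $\mathcal Lw=h$ with values in $X$, with $\Pi w=0$, and with
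\[
\|w(t)\|_{L^2}\leq\int e^{-\sigma|t-t'|}\|h(t')\|_{L^2}\,dt'\leq Bt^{-\mu}|h|_{0,\mu}\qquad(t\geq t_0-1).
\]
Interior Schauder estimates yield $|w|_{2,\mu}\leq B|h|_{0,\mu}$. We use this with $\mu=1+3\delta/4$.

\smallskip
\noindent{\em The linear equation for $\eta$.} Let
\[
M=\big(\partial_t-(m+2)\big)\Big(\partial_t+\frac{1+\delta}t\Big).
\]
A solution of $M\eta=h$ is given by
\[
\tilde h(t)=-\int_t^\infty e^{(m+2)(t-t')}h(t')\,dt',\qquad
\eta(t)=t^{-1-\delta}\int_{t_0}^t(t')^{1+\delta}\,\tilde h(t')\,dt' .
\]
We have $\eta'=\tilde h-(1+\delta)\eta/t$ and $\tilde h'=h+(m+2)\tilde h$. Since $3\delta/2<1+\delta$, it follows that
\[
|\eta|_{0,\,3\delta/2}+|\eta'|_{1,\,1+3\delta/2}\leq B|h|_{0,\,1+3\delta/2}.
\]

\smallskip
\noindent{\em The nonlinear terms.} We work on the ball $\|(\eta,w)\|\leq1$, with $t_0$ large. We write $\mathcal O(\mu)$ for an expression in $(\eta,w)$ that is bounded and Lipschitz in the norm $|\cdot|_{0,\mu}$, uniformly in $t_0$. Orders add under products. We have
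\[
a=\mathcal O(\delta),\qquad a',a''=\mathcal O(1+\delta),\qquad j^2w=\mathcal O(1+3\delta/4),
\]
where $j^2w$ is the $2$-jet of $w$.

Now $E(u)$ is a smooth function of $x,a,a',a''$ and $j^2w$. Taylor's formula, Lemma \ref{phase}(b) and (ii) give
\[
mE(u)=\big(a''-(m+2)a'\big)\psi+\mathcal Lw+a^kb+R .
\]
Here $R$ is a finite sum of smooth functions of these variables, each multiplied either by $a^{k+1}$ or by a product of two factors. The first factor is a component of $(a,a',a'',j^2w)$, and the second is a component of $(a',a'',j^2w)$. Hence $R=\mathcal O(1+7\delta/4)$. It takes values in $X$, because all the other terms do.

By \eqref{a0} we have $a''-(m+2)a'-ca^k=M\eta+\rho$, where
\[
\rho=a_0''-c\big(a^k-a_0^k-ka_0^{k-1}\eta\big)-(1+\delta)\Big(\frac{\eta'}t-\frac\eta{t^2}\Big).
\]
Since $\delta\leq1$, we get $\rho=\mathcal O(1+2\delta)$. The equation $E(u)=0$ is thus equivalent to the system
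\begin{align*}
M\eta&=-\rho-\Pi R=\mathcal O(1+7\delta/4),\\
\mathcal Lw&=-a^kb^\perp-R^\perp=\mathcal O(1+\delta).
\end{align*}
Each right hand side decays faster, by a factor $t^{-\delta/4}$, than the corresponding linear estimate requires. Applying the two right inverses, we obtain a map on the unit ball whose norm and Lipschitz constant are at most $Bt_0^{-\delta/4}$. For large $t_0$ it has a fixed point.

The resulting $u$ has the stated expansion. It is a $C^{2,1/2}$ solution of a smooth equation which is elliptic near $u_0$, so it is smooth.
\end{proof}

\paragraph{\bf The embedding}
Let $L=F_u((t_0,\infty)\times\Sigma)$. Since $|F_u|=e^{-t}$, the map $F_u$ is a proper special Lagrangian immersion into the punctured ball of radius $e^{-t_0}$. In the coordinates \eqref{chart}, the slice $r^{-1}L\cap S^{2m-1}$ is given by
\begin{equation}\label{slice}
(q,p)=(u_0,\nabla u_0)+At^{-\delta}(\psi,\nabla\psi)+O(t^{-3\delta/2}).
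\end{equation}
A double point occurs only if \eqref{slice} takes the same value at $x$ and $x+\gamma$ for some $\gamma\in\Gamma_0\setminus\Gamma$. In cases (A) and (B) there is no such $\gamma$. In case (D) the link of $C^m$ is embedded, so by compactness there are no double points for large $t$.

In case (C) it suffices, again by compactness, to prove that $\varphi(x+\gamma)-\varphi(x)$ never vanishes together with its gradient. By \eqref{shift}, translation by $\gamma$ adds $2\tau_i$ to $s_i$, where $(\tau_1,\tau_2,\tau_3)=\frac{\pi\chi}7(1,4,2)$ and $7\nmid\chi$. Put
\[
\zeta_j=\sin\tau_j\;e^{i(s_j+\tau_j)}=\xi_j+iy_j\qquad(j=1,2,3).
\]
The difference equals $-2\sum\xi_j$, and its gradient is $2\sum y_j\alpha^j$. If both vanish, then $\sum\xi_j=0$ and the $y_j$ have a common value $y$. Since $\sum(s_j+\tau_j)=\pi\chi$, the product of the $\zeta_j$ is real. Therefore
\[
0=\operatorname{Im}(\zeta_1\zeta_2\zeta_3)=-y\Big(y^2+\frac12\sum_j\xi_j^2\Big),
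\]
and $y=0$. So the $|\xi_j|$ are, in some order, $\sin\frac\pi7<\sin\frac{2\pi}7<\sin\frac{3\pi}7$. The largest is strictly less than the sum of the other two, which contradicts $\sum\xi_j=0$.

Thus, after increasing $t_0$, the submanifold $L$ is embedded in all four cases.

\medskip
\paragraph{\bf The proof of Theorem \ref{t2}}
The four rows of the table correspond, in order, to cases (A), (B), (D) and (C). The volume of $L\cap\{|z|<r\}$ is $O(r^m)$, and that of $L\cap\{|z|=r\}$ is $O(r^{m-1})$. So $L$ defines an integral current without boundary in the open ball. This current is calibrated, hence area minimizing \cite{HL}.

Since $u\to u_0$ in $C^2$ as $t\to\infty$, the rescalings of $L$ converge to the cone parametrized by $F_{u_0}$. This parametrization covers $C$ seven times in case (C), and once in the other cases. The cone is not a plane, so $0$ is a singular point.

Finally, the link of $C$ is a compact embedded submanifold, transverse to the fibres $x=\mathrm{const}$. If one of its points is moved a small distance along a fibre, the distance of the new point from the link is comparable to the displacement. By \eqref{slice}, all displacements are $O(t^{-\delta})$. At any fixed $x$ with $\psi(x)\neq0$, the displacement is bounded below by a positive multiple of $t^{-\delta}$. Since $t=|\log r|$, both bounds on $d_H$ follow. \qed

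\end{document}
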